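\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\O{{\mathcal O}}
\def\N{{\mathcal N}}
\def\HH{{\mathcal H}}
\def\SS{{\mathcal S}}
\def\Fr{{\mathfrak F}}
\def\Sym{\operatorname{Sym}}
\def\Hom{\operatorname{Hom}}
\def\SL{\operatorname{SL}}
\def\val{\operatorname{val}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title[Isolated curves with general moduli]{On isolated curves of fixed genus and general moduli in Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be any Calabi-Yau threefold with finite fundamental group. We prove that for every sufficiently large $g$, the smooth curves of genus $g$ that admit an infinitesimally rigid immersion into $Y$ are Zariski dense in $M_g$. With $n$ marked points, they are Zariski dense in $M_{g,n}\times Y^n$ as soon as $g$ exceeds a linear function of $n$. The curves are constructed $p$-adically, without degenerating $Y$.
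\end{abstract}

\maketitle

\section{Introduction}

On a Calabi-Yau threefold the space of curves of any given degree and genus has expected dimension zero. Curve counting theories are modelled on the picture that each genus contributes an infinite supply of isolated curves. In this paper we ask whether these curves exist on an arbitrary Calabi-Yau threefold, and which abstract curves they are.

Clemens \cite{cl} found isolated rational curves of unbounded degree on the general quintic, and his method was developed for Calabi-Yau complete intersections in \cite{katz,og,EJS,kl}. Knutsen \cite{kn} repaired and extended \cite{kl}. He obtained smooth isolated curves of unbounded degree on the general complete intersection of each type, in a finite range of genera ($g\leq 22$ for the quintic). Yu \cite{yu} added examples up to genus $29$. Zahariuc \cite{za} constructed geometrically rigid maps of every genus to the very general quintic. Ran \cite{ran} constructed smooth isolated curves of every genus and every large degree on the general threefolds of types $(5)$ and $(2,4)$, leaving the other types open.

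All these constructions degenerate the threefold. They therefore apply to the general member of particular families, and cannot reach, for instance, a rigid threefold. They also do not describe the moduli of the curves.

Our main result applies to every Calabi-Yau threefold. It says that isolated curves of a fixed large genus satisfy no algebraic condition, either on their moduli or on their position. (See the end of the introduction for definitions.)

\begin{theorem}\label{main}
Let $Y$ be a Calabi-Yau threefold. There is an integer $g_0$ such that for all $n\geq0$ and $g\geq (n+1)g_0$ the set
\[
\big\{\big([C,y_1,\ldots,y_n],f(y_1),\ldots,f(y_n)\big)\;\big|\; f:C\to Y \mbox{ is isolated of genus } g\big\}
\]
is Zariski dense in $M_{g,n}\times Y^n$.
\end{theorem}

The isolated maps of given genus and bounded degree are finite in number, being isolated points of a moduli space of finite type. So only countably many points of $M_g$ occur, and density is the most one can ask for. Moreover, an isolated map is an \'etale cover of the normalization of its image, and nontrivial \'etale covers are not dense in $M_g$. We thus obtain:

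\begin{cor}\label{cor}
For every Calabi-Yau threefold $Y$ and every large $g$, there are infinitely many integral curves in $Y$ whose normalizations are isolated, Brill-Noether-Petri general curves of genus $g$. Their degrees are unbounded and their union is Zariski dense.
\end{cor}

In particular $Y$ is not algebraically hyperbolic in the sense of \cite{de}. The weaker statement that $Y$ is not Kobayashi hyperbolic is proved, in all dimensions and by analytic methods, in \cite{oai}.

Unlike the curves of \cite{kn,ran}, ours are only shown to be immersed, and we do not exclude that their images have multiple points. We also do not obtain every large degree, and the method says nothing about small genera, in particular about rational curves.

The idea of the proof is as follows. We take a rigid nodal curve $D\to Y$ and some smooth curves $A\subset Y$ meeting it. Modulo a large prime $p$ we replace the inclusion of each $A$ by its composition with Frobenius, which raises the degree and preserves the genus. We then lift the union to characteristic zero. The lifts correspond to the solutions of a system of the form
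\begin{equation}\label{eq:intro}
t_i^p=p\,h_i(t)+\cdots,
\end{equation}
where $t$ stands for the moduli of the curves $A$ and of the attaching points. The functions $h_i$ depend on $p$ in a way that we cannot control. However, as $p\to\infty$ they converge to the periods of a linear problem for a flat bundle in characteristic zero. The holonomy of $Y$ forces this bundle to have dense monodromy, and this provides all the genericity we need.

In Section \ref{sec:conf} we construct $D$ and the curves $A$. Section \ref{sec:flat} treats the linear problem, and Section \ref{sec:lin} transfers the result to large characteristic. In Section \ref{sec:frob} we show that \eqref{eq:intro} has approximate solutions behaving like generic points. The proof of Theorem \ref{main} is completed in Section \ref{sec:proof}.

Several ingredients have a history. Raising degrees by Frobenius is Mori's idea \cite{mori}. Lifting rigid stable maps from characteristic $p$ was used for $K3$ surfaces in \cite{BHT}. Lemma \ref{lemma:finite} is a variant of the rigidity of finite projective geometries, cf.\ \cite{AZ}. Proposition \ref{prop:flat}(iii) is a twisted analogue of the vanishing $H^0(\N(-2))=0$ for space curves \cite{EH}. Lemma \ref{lemma:frob} is an elementary local instance of the principle, made precise in \cite{hr}, that $t$ and $t^p$ are independent for large $p$.

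\subsection*{Conventions and definitions}
A \emph{Calabi-Yau threefold} is a smooth complex projective threefold $Y$ with trivial canonical bundle and finite fundamental group. Then $h^1(\O_Y)=h^2(\O_Y)=h^0(T_Y)=0$, and the Ricci-flat metrics on $Y$ have holonomy $SU(3)$ \cite{be}.

A nonconstant morphism $f:C\to Y$ from a smooth connected projective curve is \emph{isolated} if its normal sheaf $\N_f=f^*T_Y/T_C$ has no nonzero section. In this case $\N_f$ has no torsion, so $f$ is an immersion.

The valuation on $\overline{\QQ}_p$ is normalized by $\val(p)=1$.

\section{Rigid configurations of complete intersection curves}\label{sec:conf}

\begin{lemma}\label{lemma:group}
There is an integer $j$ such that the only closed subgroup of $\SL_3(\CC)$ acting irreducibly on $\Sym^j\CC^3$ is $\SL_3(\CC)$.
\end{lemma}

\begin{proof}
Such a group $G$ is irreducible on $\CC^3$, hence reductive. If its identity component is not abelian, that component is $SO_3$ or $\SL_3$. In the first case $G$ preserves a conic, which is impossible for $j\geq2$. Otherwise $G$ is monomial or finite, and by Jordan's theorem it has an abelian subgroup of bounded index. Its irreducible representations then have bounded dimension.
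\end{proof}

We fix such a $j$. The bundle $\Sym^jT_Y$ is Hermite-Einstein with irreducible holonomy, hence stable. By the restriction theorem \cite{MR} there is a very ample line bundle $L$, with $W:=H^0(L)$, such that for a general two-dimensional subspace $\ell\subset W$ the base locus $\Gamma_\ell$ is a smooth connected curve on which $\Sym^jT_Y$ is stable. We call pencils and curves with these properties \emph{admissible}. They have genus $\gamma=L^3+1\geq3$. The Koszul complex and Clifford's theorem give
\begin{equation}\label{eq:h0}
H^0(\N_{\Gamma_\ell/Y})=\Hom(\ell,W/\ell),\qquad h^0(\N_{\Gamma_\ell/Y})\leq\gamma+1<3\gamma-3.
\end{equation}

An \emph{incidence} between smooth curves $\Gamma,\Gamma'\subset Y$ is a common point $x$ at which their tangent lines differ. Its \emph{form} is the linear form, defined up to a scalar,
\[
H^0(\N_{\Gamma/Y})\oplus H^0(\N_{\Gamma'/Y})\longrightarrow T_xY/(T_x\Gamma+T_x\Gamma'),\qquad(\nu,\nu')\mapsto\nu(x)-\nu'(x).
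\]
The deformations of the two curves that still meet near $x$ are cut out by one equation, and the form is the differential of that equation.

We use the theorem of Cassels \cite{ca}: a finitely generated domain of characteristic zero embeds into $\ZZ_p$ for infinitely many $p$, in such a way that a prescribed nonzero element becomes a unit. Thus $(Y,L)$ has a good reduction over $\FF=\FF_{p_0}$ for arbitrarily large primes $p_0$.

\begin{lemma}\label{lemma:finite}
Let $p_0$ be large. For each admissible pencil $\ell$ defined over $\FF$, let $\nu_\ell\in\Hom(\ell,W/\ell)\otimes\overline{\FF}$. If the forms of all incidences between the curves $\Gamma_\ell$ vanish on $(\nu_\ell)$, then all $\nu_\ell$ are zero.
\end{lemma}

\begin{proof}
Pencils and the vectors $h,h',\ldots$ are taken over $\FF$, and ``almost all'' means all but a proportion $O(1/p_0)$.

Let $h\neq0$ lie in an admissible pencil. Call two admissible pencils $\ell,\ell'$ containing $h$ \emph{transversal} if the base scheme of $\ell+\ell'$ is finite and reduced. Given $\ell$, almost all $\ell'\ni h$ are admissible and transversal to it. The sections of $L$ vanishing on the base scheme are those of $\ell+\ell'$, so the incidences give
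\[
\nu_\ell(h)\equiv\nu_{\ell'}(h)\mod \ell+\ell'.
\]
Choose transversal $\ell_1,\ell_2$, and $\psi(h)\in W\otimes\overline{\FF}$ with $\psi(h)\equiv\nu_{\ell_i}(h)$ modulo $\ell_i$ for $i=1,2$. For almost all $\ell\ni h$ we have $(\ell+\ell_1)\cap(\ell+\ell_2)=\ell$, whence
\begin{equation}\label{eq:psi}
\nu_\ell(h)\equiv\psi(h)\mod\ell .
\end{equation}
Repeating the argument with two of these pencils in place of $\ell_1,\ell_2$ gives \eqref{eq:psi} for every admissible $\ell\ni h$.

By \eqref{eq:psi}, for almost all pairs we can write
\[
\psi(h+h')-\psi(h)-\psi(h')=b(h,h+h')\,h+b(h',h+h')\,h'
\]
with scalars $b(\cdot,\cdot)$. Expand $\psi(h+h'+h'')$ in two ways and compare the coefficients of $h$. This gives $b(h_1,h_2)+b(h_2,h_3)=b(h_1,h_3)$ for almost all triples. Fixing a suitable $h_3$, we get $b(h_1,h_2)=b(h_1)-b(h_2)$ almost everywhere, for a function $b$ of one variable. After replacing $\psi(h)$ by $\psi(h)+b(h)h$, the map $\psi$ is additive on almost all pairs.

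It therefore agrees almost everywhere with an additive map $\xi$, namely $\xi(h)=$ the most frequent value of $\psi(h+h')-\psi(h')$, see \cite{BLR}. As $\FF$ is a prime field, $\xi$ is linear. For any $h$ as above and almost all $h'$, the maps $\psi$ and $\xi$ agree at $h'$ and $h+h'$, so that $\psi(h)-\xi(h)\in\langle h,h'\rangle$. Hence $\psi(h)\equiv\xi(h)$ modulo $h$, and every $\nu_\ell$ is induced by $\xi$.

Now consider an incidence at a point $x\in Y(\FF)$ between $\Gamma_\ell$ and $\Gamma_{\ell'}$, where $\ell\cap\ell'=0$. Up to a scalar, $\ell+\ell'$ contains a unique $h$ singular at $x$, and the incidence says that $\xi(h)$ vanishes at $x$. The triples $(x,\ell,\ell')$ form a geometrically irreducible variety dominating the conormal variety of $Y\subset\PP(W^\vee)$. By the Lang-Weil estimates its $\FF$-points lie on no hypersurface of bounded degree. So the vector field on $\PP(W^\vee)$ defined by $\xi$ is tangent to $Y$. Since $H^0(T_Y)=0$ and $Y$ is nondegenerate, $\xi$ is a scalar.
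\end{proof}

\begin{prop}\label{prop:conf}
Over $\CC$ there are two finite collections $\{\Gamma\}$ and $\{A\}$ of admissible curves, a finite set $E$ of incidences between curves $\Gamma$, and for each $A$ a finite set $E_A$ of incidences between $A$ and curves $\Gamma$, such that:
\begin{itemize}
\item[(i)] the forms of $E$ are a basis of the dual of $\bigoplus H^0(\N_{\Gamma/Y})$;
\item[(ii)] the forms of $E_A$, restricted to $H^0(\N_{A/Y})$, span its dual;
\item[(iii)] each $\Gamma$ has at least $2\gamma$ distinct points that occur in the sets $E_A$;
\item[(iv)] the graph formed by the curves and these incidences is connected.
\end{itemize}
\end{prop}

\begin{proof}
Over $\overline{\FF}$, take for $\{\Gamma\}$ all the curves of Lemma \ref{lemma:finite}. By the lemma we can choose $E$ satisfying (i). On each $\Gamma$ choose incidences at $2\gamma$ distinct points. For each of them let $A$ be a new copy of the other curve involved. The form of this incidence is nonzero on $H^0(\N_{A/Y})$, as $\N_{A/Y}$ is globally generated. By the lemma it can be completed to a basis of the dual by forms of other incidences of $A$. This defines $E_A$.

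The equations of all the chosen incidences have invertible Jacobian. By Hensel's lemma the configuration lifts to the Witt vectors of $\overline{\FF}$, which we embed in $\CC$ over a field of definition of $Y$. Finally we pass to a connected component of the graph.
\end{proof}

Several incidences may take place at the same point. We separate them by passing to \'etale covers, which also allows us to prescribe the genus.

\begin{prop}\label{prop:D}
Given $k_1$, there is an integer $g_0$ with the following property. For $n\geq0$ and $g\geq(n+1)g_0$ there are a possibly disconnected nodal curve $D$, an unramified morphism $\varphi:D\to Y$ making the components of $D$ \'etale covers of the curves $\Gamma$, and distinct smooth points $x_1,\ldots,x_k\in D$, each labelled by an incidence in some $E_A$ over which it lies, such that:
\begin{itemize}
\item[(a)] $H^0(\N_\varphi)=H^1(\N_\varphi)=0$;
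\item[(b)] every incidence in every $E_A$ labels at least $k_1$ points;
\item[(c)] $H^1\big(\varphi^*T_Y(\sum x_i-\sum y_l)\big)=0$ for any smooth points $y_1,\ldots,y_n$;
\item[(d)] gluing the $x_i$ to distinct points of the corresponding curves $A$ gives a connected curve of arithmetic genus $g$.
\end{itemize}
\end{prop}

\begin{proof}
We have $\N_{\Gamma/Y}\simeq L|_\Gamma^{\oplus2}$ and $\deg L|_\Gamma=\gamma-1$. Let $q$ be a large prime. By \cite{ray}, the torsion points of the divisor $\{\eta\,|\,h^0(L|_\Gamma\otimes\eta)\neq0\}\subset\operatorname{Pic}^0\Gamma$ lie in finitely many translates of proper abelian subvarieties. So it contains $O(q^{2\gamma-2})$ points of order $q$, whereas there are more than $q^{2\gamma-1}$ subgroups of order $q$. Hence there is a connected cyclic \'etale cover $\widetilde\Gamma\to\Gamma$ of degree $q$ on which $\N_{\Gamma/Y}$ acquires no new sections. We obtain $D$ by gluing these covers with one node over each incidence in $E$, using distinct points.

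A section of $\N_\varphi$ induces on each $\widetilde\Gamma$ a normal field with at most simple poles at the nodes, in the direction of the other branch. Both residues at a node $e$ are given by its smoothing parameter $u_e$. Pair these fields with $\bigoplus H^0(\N_{\Gamma/Y})$, using $\wedge^2\N_{\Gamma/Y}\simeq\omega_\Gamma$. The residue theorem shows that the $u_e$ are the coefficients of a linear relation between the forms of $E$. By Proposition \ref{prop:conf}(i) they vanish. The normal fields are then regular and killed by all forms of $E$, so they vanish too. As $\chi(\N_\varphi)=0$, this proves (a).

Over each point of $\Gamma$ occurring in the sets $E_A$, choose any number between $q-q/(2\gamma)$ and $q-|E|$ of smooth points of $\widetilde\Gamma\subset D$. For large $q$ they can be labelled as in (b). Each $\widetilde\Gamma$ carries at least $(2\gamma-1)q$ of them, and $\omega_D$ has degree at most $(2\gamma-2)q+|E|$ on it. Since $\varphi^*T_Y$ is semistable of degree zero on $\widetilde\Gamma$, Serre duality gives (c) if $q>|E|+n$.

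The genus in (d) is an affine function of $q$ plus $k$. So it takes all integer values in an interval $[c_1q+O(1),c_2q+O(1)]$, where $0<c_1<c_2$. As the ratio of consecutive primes tends to $1$, the proposition follows.
\end{proof}

\section{Sections of flat bundles with prescribed poles}\label{sec:flat}

In this section $A$ is a smooth projective complex curve of genus $\gamma\geq3$, and
\[
0\longrightarrow V\longrightarrow U\longrightarrow\Lambda\otimes\O_A\longrightarrow0
\]
is an exact sequence of bundles with connection $\nabla$, the last one being trivial. We assume:
\begin{itemize}
\item[(A1)] $V$ has rank $3$ and its monodromy is Zariski dense in $\SL_3$;
\item[(A2)] $\dim\Lambda=3\gamma-2$, and $c$ is a nonzero linear form on $\Lambda$ such that $\Lambda_0\subsetneq\ker c$, where $\Lambda_0$ is the space of flat sections of $U$.
\end{itemize}
Note that $\Lambda_0$ injects into $\Lambda$ by (A1).

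A \emph{frame} at $a\in A$ is a linear map $\alpha=(\alpha^1,\alpha^2,\alpha^3):U_a\to\CC^3$ that is bijective on $V_a$. Its \emph{type} consists of its determinant on $V_a$, taken with respect to a flat trivialization of $\det V$, and its restriction to $\Lambda_0$. The pairs $(a,\alpha)$ of a given type form an irreducible variety $\Fr$. Every frame extends uniquely to a flat germ of frames.

\begin{lemma}\label{lemma:dense}
A flat germ of frames is Zariski dense in $\Fr$.
\end{lemma}

\begin{proof}
Let $G$ be the Zariski closure of the monodromy of $U$. The kernel of $G\to\SL(V_a)$ is a submodule of $\Hom(\Lambda,V_a)$, so it equals $\Hom(\Lambda/\Lambda_1,V_a)$ for some $\Lambda_1\supseteq\Lambda_0$. On the preimage of $\Lambda_1$ in $U_a$ the group $G$ acts through $\SL(V_a)$, so this preimage splits and $\Lambda_1=\Lambda_0$. Hence $G$ is transitive on the fibre of $\Fr$ over $a$. The closure of a flat germ contains all its analytic continuations, and the lemma follows.
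\end{proof}

Fix types $\Fr_1,\ldots,\Fr_k$ and let $\nu_i\in\Lambda_0^\vee$ be the restriction of $\alpha^3$ for $\alpha$ in $\Fr_i$. For each $i$ fix a nonconstant rational function $z$ on $A$, to serve as a local coordinate. Given $(a_i,\alpha_i)\in\Fr_i$, with $t_i=z(a_i)$, we look for a meromorphic section $s$ of $U$, with constant image in $\Lambda$ and no poles outside the $a_i$, such that $c(s)=1$ and
\begin{equation}\label{eq:exp}
\alpha_i(s)=\frac{(u_i,0,0)}{z-t_i}+(e_i,-\tau_i,0)+\beta_i\,(z-t_i)+\cdots
\end{equation}
for some $u_i,e_i,\tau_i\in\CC$ and $\beta_i\in\CC^3$. The \emph{homogeneous problem} is the same with $c(s)=0$.

\begin{prop}\label{prop:flat}
There is an integer $k_1$, depending only on $\gamma$, with the following property. Assume that there are $k_1$ disjoint nonempty sets of indices, on each of which the $\nu_i$ span $\Lambda_0^\vee$. Then for a general point of $\prod\Fr_i$:
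\begin{itemize}
\item[(i)] the homogeneous problem has no nonzero solution, and \eqref{eq:exp} has a unique solution $s$;
\item[(ii)] $(a_i,u_i,e_i,\beta_i)_i$ is a general point of $(A\times\CC^5)^k$;
\item[(iii)] the section $\omega=\nabla s$ of $V\otimes\omega_A(2\sum a_i)$ has no zeros, and no nonzero $\lambda\in H^0(V^\vee\otimes\omega_A(\sum a_i))$ satisfies $\lambda(\omega)=0$.
\end{itemize}
\end{prop}

\begin{proof}
No step of the Harder-Narasimhan filtration of $V$ is $\nabla$-invariant, so consecutive slopes differ by at most $2\gamma-2$. Hence there is $k_0$, depending only on $\gamma$, such that for $k\geq k_0$ and general data $H^1(V(\sum a_i-3a))=0$ for all $a\in A$, and $H^1$ also vanishes for the sheaf of sections of $V$ with simple poles at the $a_i$ in general prescribed directions.

(i) Let $\HH_k$ be the space of sections with constant image in $\Lambda$ and polar parts as in \eqref{eq:exp}, and let $\HH_k^0$ be its subspace $c=0$. For $k\geq k_0$ we have
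\[
\dim\HH_k=\chi(V)+k+\dim\Lambda=k+1,\qquad\dim\HH_k^0=k.
\]
Let $l_i(s)$ be the third coordinate of the constant term at $a_i$, and let $K_k\subseteq\HH_k^0$ be the common kernel of $l_1,\ldots,l_k$. We must show that $K_k=0$. We start from $\dim K_{k_0}\leq k_0$ and add one general frame $(a,\alpha)\in\Fr_{k+1}$ at a time.

For $\mu\in V_a$ let $s_{a,\mu}$ be a section with $c=0$, the allowed poles at $a_1,\ldots,a_k$, and a simple pole at $a$ with residue $\mu$. It is unique modulo $\HH_k^0$. Together with $\HH_k^0$, the sections $s_{a,\mu}$ for general $(a,\mu)$ span all sections with $c=0$ having additional simple poles at any number of general points. Such sections realize every element of $\ker c$ together with every value of $(l_1,\ldots,l_k)$.

Suppose $K_k\neq0$. A nontrivial combination of the $l_i$ vanishes on $\HH_k^0$, and by the last paragraph it does not vanish on a general $s_{a,\mu}$. Hence $K_{k+1}=K_k\cap\ker l_{k+1}$. Now $\alpha^3$ is a general form on $U_a$ extending $\nu_{k+1}$. So $K_{k+1}\neq K_k$, unless $K_k$ consists of flat sections killed by $\nu_{k+1}$. The dimension therefore drops each time we run through a spanning set of indices.

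Suppose $K_k=0$, and normalize $s_{a,\mu}$ so that $l_1,\ldots,l_k$ vanish on it. The images of these sections span $\ker c$, so by (A2) the image of a general one is not in $\Lambda_0$. Adding to $\alpha^3$ a form on $\Lambda/\Lambda_0$ changes neither the type nor the direction of the pole, and makes $l_{k+1}(s_{a,\mu})\neq0$. Thus $K_{k+1}=0$. This proves (i) when $k_1\geq2k_0$.

(ii) Let $\SS_k$ be the variety of all $(a_1,\ldots,a_k,s)$, where $s$ has constant image in $\Lambda$, has $c(s)=1$, and has simple poles precisely at the $a_i$, in arbitrary directions. It is irreducible of dimension $4k$. For such an $s$ the constant term at $a_i$ does not lie in $V_{a_i}+\Lambda_0$, because $c(s)=1$. So the frames at $a_i$ of type $\Fr_i$ satisfying \eqref{eq:exp} form an irreducible subvariety of codimension $3$. The variety $\widetilde\SS_k$ of points of $\SS_k$ together with such frames is therefore irreducible, of the same dimension as $\prod\Fr_i$.

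Adding multiples of $c$ to the $\alpha_i^3$, we see that the solution in (i) is a general element of $\HH_k$ with $c=1$. Its residues are therefore nonzero. So $\widetilde\SS_k\to\prod\Fr_i$ is birational, and we may choose first a general $s\in\SS_k$ and then general frames satisfying \eqref{eq:exp}. The residue and the linear coefficient of $s$ at $a_i$ are independent vectors of $V_{a_i}$. A frame of given determinant can map them to any independent pair $(u_i,0,0),\beta_i$. The number $e_i$ can then be changed at will by adding a multiple of $c$ to $\alpha_i^1$. This proves (ii).

(iii) Let $s\in\SS_k$ be general, with $k\geq k_0$. Vanishing of $\omega$ at a given point imposes three conditions, so $\omega$ has no zeros. The kernel $M$ of
\[
\omega:V^\vee\otimes\omega_A(\textstyle\sum a_i)\longrightarrow\omega_A^2(3\sum a_i)
\]
thus has rank $2$ and $\chi(M)=0$. Put $\kappa_k=h^0(M)$. As $\kappa_{k_0}$ is bounded in terms of $\gamma$, it suffices to show that $\kappa_{k+1}\leq\max(\kappa_k-1,0)$.

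Let $s_1$ be a section of $V(\sum a_i+a)$ with general residue $\mu$ at a general point $a$. Use a flat trivialization and a coordinate $z$ centered at $a$. If $\lambda=(\lambda_{-1}/z+\lambda_0+\cdots)dz$ kills $\nabla(s+\varepsilon s_1)$ and $\varepsilon\neq0$, the two leading coefficients give
\begin{equation}\label{eq:lam}
\lambda_{-1}(\mu)=\lambda_0(\mu)=0.
\end{equation}
Letting $\varepsilon\to0$, we see that $\kappa_{k+1}$ is at most the dimension of the space of $\lambda\in H^0(M(a))$ satisfying \eqref{eq:lam}. The residue $\lambda_{-1}$ lies in the general line $M_a\cap\mu^\perp$ of $M_a$.

If $\kappa_k>0$, then $h^1(M)>0$, and Serre duality forces $\lambda_{-1}=0$. The second condition in \eqref{eq:lam} then cuts out a proper subspace of $H^0(M)$.

If $\kappa_k=0$, there is up to a scalar one nonzero $\lambda$ with residue in this line. Write $\omega=(\omega_0+\omega_1z+\cdots)dz$. The vectors $\omega_0,\omega_1$ are independent, since $\omega$ does not span a $\nabla$-invariant line bundle. From $\lambda(\omega)=0$ we get $\lambda_0(\omega_0)=-\lambda_{-1}(\omega_1)\neq0$. Adding to $\mu$ a multiple of $\omega_0$ does not change the line, and makes $\lambda_0(\mu)\neq0$. Hence $\kappa_{k+1}=0$.
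\end{proof}

\section{Lifting Frobenius, linear theory}\label{sec:lin}

From now on we fix the data of Propositions \ref{prop:conf} and \ref{prop:D}, with $k_1$ as in Proposition \ref{prop:flat}. The following choices are made for each curve $A$.

Let $B'\subset A$ be the set of points occurring in $E_A$. For $b\in B'$ let $I_b$ be the set of indices $i$ labelled by an incidence of $E_A$ at $b$. Let $B''$ be a set of $3\gamma-3$ general points, so that
\begin{equation}\label{eq:B}
H^0(T_A(B''))=H^1(T_A(B''))=0.
\end{equation}
Put $B=B'\cup B''$ and $A^\circ=A\setminus B$. At each $b\in B$ choose algebraic local coordinates on $Y$ in which $A$ is the third axis. We write $z$ for the resulting coordinate on $A$, and $v=(0,0,1)$. Choose a local coordinate $w$ on $D$ at $x_i$. For $i\in I_b$ we have $\varphi=m_iw+\cdots$, where $m_i$ is not proportional to $v$.

We introduce parameters $t=(t',t'')$, say $d$ in total for all the curves $A$. The parameters $t'=(t_i)$ define points $a_i=\{z=t_i\}$ near $b$, for $i\in I_b$. The parameters $t''=(t_b)_{b\in B''}$ deform $A$ by gluing in the disc at $b$, with coordinate $\zeta$, through $z=\zeta+t_b/\zeta$. By \eqref{eq:B} this deformation is versal. Let $\delta$ be the product of the differences $t_i-t_{i'}$ with $i\neq i'$ in the same $I_b$.

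Let $R\subset\CC$ be a finitely generated ring over which all data are defined and all the open conditions met so far hold. By \cite{ca} there is an infinite set of primes $p$, with embeddings $R\subset\ZZ_p$, such that each nonzero element of $R$ is a unit for all but finitely many of them. We consider only these primes.

As $A^\circ$ is smooth and affine, Frobenius lifts to its $p$-adic completion. Composing with the inclusion we get a map $f_0$ from this completion to $Y$. Its expansion at $b$ is $(z^p+p\,\vartheta_b)v$, with $\vartheta_b$ in the $p$-adic completion of $\ZZ_p((z))$. For a section $\xi$ of $f_0^*T_Y$ put $s_b=\vartheta_bv+\xi$, a triple of Laurent series. We denote by $[\;]_{<0}$, $[\;]_{\geq0}$, and so on, the parts of a Laurent series in the indicated degrees.

Consider the following inhomogeneous linear system in the unknowns $\xi$, $(\tau_b)_{b\in B''}$ and $(u_i,e_i,\tau_i)$:
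\begin{equation}\label{eq:L}
\begin{aligned}
\big[s_b(\zeta+t_b/\zeta)\big]_{<0}+\tau_b\,v\,\zeta^{-p}&=0 &&(b\in B''),\\
[s_b]_{<0}&=\textstyle\sum_{i\in I_b}u_im_i/(z-t_i)\quad &&(b\in B'),\\
s^{(i)}(t_i)&=e_im_i-\tau_iv &&(i\in I_b),
\end{aligned}
\end{equation}
where
\[
s^{(i)}(z)=[s_b]_{\geq0}+\sum_{i'\in I_b\setminus\{i\}}\frac{u_{i'}m_{i'}}{z-t_{i'}}.
\]
We also put $\beta_i=(ds^{(i)}/dz)(t_i)$. There is one unknown $\tau$ for each parameter $t$. When the system has a unique solution, we denote the vector of these unknowns by $h(t)$.

A \emph{test polynomial} is a nonzero polynomial $\Pi(u,e,\beta)$ with coefficients in the localization of $R[[t]]$ at the ideal $(t'')$, whose Taylor coefficients with respect to $t''$ are rational functions of the points $a_i$. We write $\Pi(t)$ for its value on the solution of \eqref{eq:L}.

\begin{prop}\label{prop:lin}
Let $\Pi$ be a test polynomial. There is an integer $K$ such that for infinitely many $p$ there is a series $P\in\ZZ_p[[t]]$, divisible by $\delta$ and nonzero modulo $(p)+(t)^K$, with the following properties:
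\begin{itemize}
\item[(i)] the linear part of \eqref{eq:L} is invertible where $P\neq0$, and $P$ times its inverse is integral;
\item[(ii)] $P/\det(\partial h/\partial t)$ and $P/\Pi(t)$ belong to $\ZZ_p[[t]]$.
\end{itemize}
\end{prop}

\begin{proof}
The system is a direct sum over the curves $A$.

\emph{Step 1: a bundle with connection modulo $p$.} Let $V_p=F^*(T_Y|_A)$ be the Frobenius pullback, with its canonical connection. Let $\Lambda$ be the space with coordinates $(c,(\tau_b)_{b\in B''})$. On $A^\circ$ put $U_p=V_p\oplus\Lambda\otimes\O$, with the connection
\[
\nabla(\xi,c,\tau)=(\nabla\xi+c\,df_0/p,\;dc,\;d\tau).
\]
Extend $U_p$ to $A$ by declaring $(\sigma_b,c,\tau)$ to be a trivialization at $b$, where
\[
\sigma_b=\xi+c\,\vartheta_bv+\tau_bz^{-p}v\qquad(\tau_b=0\mbox{ for }b\in B').
\]
In this trivialization the first component of $\nabla$ is $d\sigma_b+c\,z^{p-1}v\,dz$. So $\nabla$ is regular, and $\sigma_b$ is flat up to order $p-1$.

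As $z^{p-1}dz$ is not exact, a flat section has $c=0$. It is then the Frobenius pullback of a section of $T_Y|_A$ with at most simple poles along $T_A$ at $B''$. By \eqref{eq:B}, flat sections thus correspond bijectively to $H^0(\N_{A/Y})$. Under this bijection the value of $\sigma_b$ at $b$ modulo $\langle m_i,v\rangle$ is the form of the incidence labelling $i$.

\emph{Step 2: the limit.} Since $T_Y|_A$ is stable, no step of the Harder-Narasimhan filtration of $V_p$ is $\nabla$-invariant, by Cartier descent. So consecutive slopes differ by at most $2\gamma-2$, cf.\ \cite{sb}, and the pairs $(U_p,\nabla)$ belong to a family of finite type over $R$. Fix a nonprincipal ultrafilter on our set of primes. The ultraproduct of the fields $\overline{\FF}_p$ contains $R$ and is isomorphic to $\CC$. Over it we obtain bundles with connection $V\subset U$ on $A$, and flat formal frames $\sigma_b$.

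A $\nabla$-invariant subbundle of $\Sym^jV$ has degree zero. It comes from invariant subbundles of degree zero of $\Sym^jV_p$, which descend to $\Sym^jT_Y|_A$. By stability it is zero or everything. Also $\det V$ is trivial as a flat bundle. Hence (A1) holds by Lemma \ref{lemma:group}. Step 1 and \eqref{eq:h0} give (A2).

For $i\in I_b$ let $\alpha_i$ be the frame $\sigma_b$, written in a basis starting with $m_i,v$. By Propositions \ref{prop:conf}(ii) and \ref{prop:D}(b), the types of these frames satisfy the hypothesis of Proposition \ref{prop:flat}. By Lemma \ref{lemma:dense}, the frames $\alpha_i$ at the points $z=t_i$ define a generic point of $\prod\Fr_i$, with values in the fraction field of $\CC[[t']]$. So the conclusions of Proposition \ref{prop:flat} hold for them.

\emph{Step 3: reduction to a finite matrix.} Choose $N_0$, independent of $p$, with $H^1(V_p(N_0B))=0$. The map sending $\xi$ to its polar terms of order greater than $N_0$ is then split surjective, with kernel free of bounded rank. Using a splitting, we solve over $\ZZ_p[[t]]$ the equations of \eqref{eq:L} that concern these terms. What remains is a square system of bounded size, as $\chi(V_p)+|B''|=0$. Its entries lie in $\delta^{-1}\ZZ_p[[t]]$.

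Modulo $p$ and any fixed power of $(t)$, this elimination only involves sections of $U_p$ with poles of bounded order, since $\zeta^{-p}\equiv z^{-p}$ modulo $t_b^p$. It therefore commutes with the ultraproduct, coefficient by coefficient in $t$. The limit system asks for a section $s$ of $U$ on $A^\circ$, with image $(1,\tau)$ in $\Lambda$, such that $\sigma_b(s)$ is regular in $\zeta$ for $b\in B''$ and \eqref{eq:exp} holds at the $a_i$. For $t''=0$ this is the problem of Section \ref{sec:flat}. So the determinant of the limit system is nonzero at $t''=0$, by Proposition \ref{prop:flat}(i). The limit of $\Pi(t)$ is nonzero as well, by Proposition \ref{prop:flat}(ii) applied to the terms of $\Pi$ of lowest order in $t''$.

\emph{Step 4: the Jacobian.} We claim that $\partial h/\partial t$ is invertible in the limit, at $t''=0$. Let $\dot t$ be a vector in its kernel and let $\dot s$ be the corresponding derivative of $s$. It is a meromorphic section of $V$, as all $\dot\tau_b$ vanish. At $b\in B''$ the section $\dot s+\dot t_b z^{-1}\,ds/dz$ is regular. At $a_i$, differentiating \eqref{eq:exp} and using $\dot\tau_i=0$, we find
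\[
\dot s+\dot t_i\frac{ds}{dz}=\frac{\dot u_im_i}{z-t_i}+\dot e_im_i+O(z-t_i).
\]
Hence $\dot s\wedge\omega$ is a section of $\wedge^2V\otimes\omega_A(\sum a_i)\simeq V^\vee\otimes\omega_A(\sum a_i)$ that kills $\omega$. By Proposition \ref{prop:flat}(iii) it vanishes, and $\dot s$ is the contraction of $\omega$ with a section of $T_A(B'')$. By \eqref{eq:B} we get $\dot s=0$, and then the polar terms above give $\dot t=0$.

After clearing denominators, the determinant of the finite system, the Jacobian determinant of $h$ and $\Pi(t)$ are thus three power series whose limits are nonzero. For infinitely many $p$ each of them has a unit coefficient in bounded degree. We take for $P$ their product times a fixed power of $\delta$.
\end{proof}

\section{The equations $t^p=p\,h(t)$}\label{sec:frob}

The series $P$ vanishes at $t=0$, so we need solutions that stay away from $P=0$.

\begin{lemma}\label{lemma:frob}
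Fix positive integers $d,K,N$, and let $p$ be large. Let $P,G_1,\ldots,G_d\in\ZZ_p[[t_1,\ldots,t_d]]$, with $P$ nonzero modulo $(p)+(t)^K$, and put $h_i=G_i/P$. Then there is a point $t^\circ\in\overline{\QQ}_p^{\,d}$ such that for all $i$
\[
\val(t_i^\circ)=\frac1p+O(p^{-3/2}),\qquad\val P(t^\circ)\leq\frac Kp,\qquad\val\Big(\frac{(t^\circ_i)^p}{p}-h_i(t^\circ)\Big)\geq\frac Np.
\]
\end{lemma}

\begin{proof}
Truncating $P$ and the $G_i$ in degree $K'=N+2K+2$ does not affect the statement, so we assume that they are polynomials of degree at most $K'$. Consider the rational map $\Phi=(t_i^p/p-h_i)_i$. By B\'ezout's theorem a general fibre has at most $(p+K')^d=p^d+O(p^{d-1})$ points. Call a point $\eta$ \emph{general of valuation $\rho$} if all its coordinates have valuation $\rho$, their residues after scaling are general, and $\Phi$ is finite and \'etale over $\eta$.

First let $\eta$ be general of valuation $\rho_0=-K/p$, and substitute $t_i=(p\eta_i)^{1/p}(1+x_i)$. On the open unit polydisc in $x$, the valuation of $P$ is constant and less than $K/p$. So the equations $\Phi(t)=\eta$ reduce to $x_i^p=0$ modulo the maximal ideal, and have $p^d$ solutions in this polydisc. Each $Q\in\{P,t_1,\ldots,t_d\}$ has a constant valuation $\lambda_Q$ on these solutions, with $\lambda_P\leq(K-1)/p$ and $\lambda_{t_i}=(1+\rho_0)/p$.

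Consider the polynomial
\[
\chi_Q(\eta,X)=a(\eta)\prod_{\Phi(t)=\eta}(X-Q(t)),
\]
where $a$ is chosen so that the coefficients are coprime polynomials in $\eta$. Its degree in $\eta$ is the number of $t$ for which $Q(t)$ has a given general value and $\Phi(t)$ lies on a general line. By B\'ezout's theorem this is $O(p^{d-1})$.

Let $\mathcal V(\rho,\lambda)$ be the Gauss valuation of $\chi_Q$ with weight $\rho$ for the $\eta_i$ and weight $\lambda$ for $X$. For $\eta$ general of valuation $\rho$ it equals $\val a(\eta)+\sum_t\min(\lambda,\val Q(t))$. Putting $\varepsilon=p^{-3/2}$, we obtain
\[
2\mathcal V(\rho,\lambda_Q)-\mathcal V(\rho,\lambda_Q-\varepsilon)-\mathcal V(\rho,\lambda_Q+\varepsilon)
=\sum_{\Phi(t)=\eta}\max\big(0,\varepsilon-|\val Q(t)-\lambda_Q|\big).
\]
For $\rho=\rho_0$ the right hand side is at least $p^d\varepsilon$. When $\rho$ moves from $\rho_0$ to $N/p$, the left hand side changes by $O(p^{d-2})$, because of the degree bound. So for $\eta$ general of valuation $N/p$, all but $O(p^{d-1/2})$ of the at least $p^d$ points of the fibre satisfy $|\val Q(t)-\lambda_Q|<\varepsilon$. Some point of the fibre satisfies this for all $d+1$ polynomials $Q$, and it is the required $t^\circ$.
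\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $g_0$ be given by Propositions \ref{prop:flat} and \ref{prop:D}, and let $g\geq(n+1)g_0$. Let $Z$ be a proper closed subset of $\overline M_{g,n}\times Y^n$ containing the boundary. We must find an isolated map whose point lies outside $Z$. We choose further distinct smooth points $y_1,\ldots,y_n\in D$, with local coordinates on $D$ at $y_l$ and on $Y$ at $\varphi(y_l)$. We may assume that these data and $Z$ are defined over $R$.

\subsection*{Deformations of $D$ with poles}
Let $D_r$ be the formal versal deformation of $D$ over $R[[r]]$, and extend to it the points $x_i,y_l$ and their coordinates. The curve $D^\circ=D\setminus\{x_i\}$ is affine, so $\varphi$ extends to a formal family of maps $\varphi_r:D_r^\circ\to Y$. A pair $(r,\eta)$, with $\eta\in H^0(D^\circ,\varphi^*T_Y)$, defines a first order deformation of $\varphi$ with poles at the $x_i$. Let $\mathcal R(r,\eta)$ be the collection of its polar parts. The kernel and cokernel of $\mathcal R$ are $H^0(\N_\varphi)$ and $H^1(\N_\varphi)$, so $\mathcal R$ is bijective by Proposition \ref{prop:D}(a).

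In particular, the equation
\begin{equation}\label{eq:R}
\mathcal R(r,\eta)=(u_i\beta_i/w)_i
\end{equation}
determines $r$, and the displacements $o_l\in\CC^3$ of the points $\varphi(y_l)$, as linear functions of the vectors $u_i\beta_i$. By Proposition \ref{prop:D}(c), the linear map
\begin{equation}\label{eq:onto}
(u_i\beta_i)_i\longmapsto(r,o_1,\ldots,o_n)\quad\mbox{is surjective.}
\end{equation}

\subsection*{The family of curves}
We join the deformed curves $A$ to $D_{\tilde r}$ by the necks
\begin{equation}\label{eq:neck}
(z-t_i)\,w_i=\tilde u_i,\qquad w_i=w-\tilde e_i,
\end{equation}
and mark the points with coordinates $\tilde\theta_l$ near the $y_l$. Let $\tilde o_l$ be the coordinates on $Y$ at $\varphi(y_l)$.

The points $a_i$ collide where $\delta=0$. They become separated, on a family of stable pointed curves, over the Fulton-MacPherson modification of $\Spec R[[t]]$ \cite{FM}. This modification is projective and is an isomorphism where $\delta\neq0$. Cover its fibre over $t=0$ by finitely many small affine charts. On each chart $(z-t_i)/\delta_i$ is a local coordinate along $a_i$ on the stable model, where $\delta_i$ is $1$ or one of the differences $t_i-t_{i'}$. So \eqref{eq:neck} is the usual plumbing family of stable curves, with parameters $\tilde u_i/\delta_i$. In particular it is versal.

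Each chart maps into an affine open subset of $\overline M_{g,n}\times Y^n$, on which we choose a nonzero function vanishing on $Z$. By versality, it pulls back to a nonzero power series
\[
\Psi(\tilde u_i/\delta_i,\;\tilde e,\;\tilde r,\;\tilde o,\;\tilde\theta)
\]
whose coefficients are regular on the chart. Their Taylor coefficients in $t''$ are rational functions of the $a_i$, since the construction makes sense for the generic positions of these points. We will use the substitution
\begin{equation}\label{eq:weights}
\tilde u=pu,\quad\tilde e=pe,\quad\tilde r=p^2r,\quad\tilde o=p^2o,\quad\tilde\theta=p^3\theta.
\end{equation}
Take the part of $\Psi$ of lowest weight for these exponents, and express $(r,o)$ in it by \eqref{eq:R}. By \eqref{eq:onto} the result is a nonzero polynomial in $(u,e,\beta,\theta)$. Fix $\theta\in\ZZ^n$ so that it stays nonzero for every chart. The product of these polynomials over the charts is a test polynomial $\Pi$, independent of $p$.

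Let $K$, $p$ and $P$ be as in Proposition \ref{prop:lin}. Choose constants $N\gg N_1\gg K$, take $p$ large, and let $t^\circ$ be given by Lemma \ref{lemma:frob}. We work over a sufficiently large finite extension of $\QQ_p$, with $t$ in the polydisc
\[
\mathfrak D=\{t\;|\;\val(t_i-t_i^\circ)\geq N_1/p\mbox{ for all coordinates}\}.
\]
On $\mathfrak D$ we have $\val\delta\leq\val P\leq K/p$.

\subsection*{The equations for the map}
As $A^\circ$ is affine and $Y$ is smooth, the formal neighbourhood of the graph of $f_0$ is isomorphic to that of the zero section of $f_0^*T_Y$. So the maps near $f_0$ are parametrized by small sections. The map given by $p\xi$ has the expansion
\[
f_b=z^pv+p\,s_b+(\mbox{terms of order at least two in }p\xi)
\]
at $b$, with integral coefficients. In the same way, after choosing a topological basis of the sections of $\varphi_r^*T_Y$, we parametrize maps $D^\circ_{p^2r}\to Y$ near $\varphi_{p^2r}$ by sections $p^2\eta$. Let $f_i(w_i)$ be the Laurent expansion of such a map at $x_i$, and put $f_i^+=[f_i]_{>0}$.

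Consider the following equations in the unknowns $(\xi,\tau,u,e,r,\eta)$:
\begin{equation}\label{eq:N}
\begin{aligned}
\big[f_b(\zeta+t_b/\zeta)\big]_{<0}&=(t_b^p-p\tau_b)\,v\,\zeta^{-p}&&(b\in B''),\\
[f_b]_{<0}&=\textstyle\sum_{i\in I_b}f_i^+\big(pu_i/(z-t_i)\big)&&(b\in B'),\\
[f_i]_{\leq0}&=g_i(t_i+pu_i/w_i)-(t_i^p-p\tau_i)\,v\quad&&(i\in I_b),
\end{aligned}
\end{equation}
where
\[
g_i(z)=[f_b]_{\geq0}+\sum_{i'\in I_b\setminus\{i\}}f_{i'}^+\big(pu_{i'}/(z-t_{i'})\big).
\]
Assume for a moment that
\begin{equation}\label{eq:tp}
t^p=p\,\tau
\end{equation}
in every coordinate. Then the first equation of \eqref{eq:N} says that the map on $A^\circ$ extends over the disc at $b\in B''$. The other two say that the maps on $A^\circ$ and $D^\circ$ both agree with the map
\[
[f_b]_{\geq0}(z)+\sum_{i\in I_b}f_i^+(w_i)
\]
on the region \eqref{eq:neck} over $b\in B'$. By the Mittag-Leffler decomposition, any extension over that region is of this form. By formal patching and the existence theorem (see \cite{HS}), the solutions of \eqref{eq:N} and \eqref{eq:tp} are therefore exactly the morphisms from the glued projective curves to $Y$ that are close to $f_0$ and $\varphi$. The same holds for first order deformations.

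\subsection*{Solving the equations}
We first solve \eqref{eq:N} alone, for $t\in\mathfrak D$ and for unknowns in the ball of valuation at least $-1/100$. Divide the first two equations and the constant term of the third by $p$, and the remaining terms of the third by $p^2$. The result is the system formed by \eqref{eq:L} and \eqref{eq:R}, up to an analytic error of valuation at least $2/5$.

Indeed, the only polar terms of $(\zeta+t_b/\zeta)^p$ besides $t_b^p\zeta^{-p}$ are $\binom p\nu t_b^\nu\zeta^{p-2\nu}$ with $p/2<\nu<p$. They have valuation at least $3/2-o(1)$. Moreover
\begin{align*}
f_i(w_i)&=\varphi(w_i+pe_i)+p^2\,(\mbox{first order deformation given by }(r,\eta))+\cdots,\\
g_i(t_i+pu_i/w_i)&=t_i^pv+p\,s^{(i)}(t_i)+p^2u_i\beta_i/w_i+\cdots.
\end{align*}
Every other neglected term carries an additional factor of valuation at least $9/10$, because $\val(t_i^{p-1})=1-o(1)$ and $\val\delta=o(1)$.

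The system \eqref{eq:L}, \eqref{eq:R} is triangular. By Proposition \ref{prop:lin}(i) and the bijectivity of $\mathcal R$, solving it loses only $O(1/p)$ in valuation. By the contraction principle, \eqref{eq:N} has a unique solution in the ball. It depends analytically on $t\in\mathfrak D$, the linearization of \eqref{eq:N} at it is invertible, and it differs from the solution of \eqref{eq:L}, \eqref{eq:R} by terms of valuation at least $1/3$.

It remains to solve \eqref{eq:tp}. On $\mathfrak D$ the differences $\tau(t)-h(t)$ and $t^p/p-(t^\circ)^p/p$ have valuation at least $1/3$. Up to such an error, \eqref{eq:tp} thus reads
\[
h(t)-h(t^\circ)=(t^\circ)^p/p-h(t^\circ),
\]
and the right hand side has valuation at least $N/p$. By Proposition \ref{prop:lin}, the inverse of $(\partial h/\partial t)(t^\circ)$ has entries of valuation at least $-2dK/p$. The Taylor coefficients of $h$ of order $\nu$ at $t^\circ$ have valuation at least $-(\nu+1)K/p$. As $N\gg N_1\gg K$, the contraction principle gives a solution $t\in\mathfrak D$ of \eqref{eq:tp}, and it is a simple zero of $\tau(t)-t^p/p$.

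\subsection*{End of the proof}
Let $f:C\to Y$ be the resulting morphism, with its $n$ marked points. By properness, $t$ defines an integral point of one of our charts. Evaluate the corresponding series $\Psi$ at \eqref{eq:weights}, with $\tilde o_l$ the coordinates of the image of the $l$-th marked point. If $\nu$ is the lowest weight occurring in $\Psi$, then by Proposition \ref{prop:lin}(ii) the part of weight $\nu$ has valuation $\nu+O(1/p)$. All other terms have valuation at least $\nu+1-o(1)$. Hence $\Psi\neq0$ at our point, which therefore lies outside $Z$. In particular $C$ is smooth. It is connected of genus $g$ by Proposition \ref{prop:D}(d).

Finally, consider a first order deformation of $(C,f)$. By versality, the deformation of $C$ is given by a tangent vector in the variables $(t,u,e,r)$. Restricting the deformed map to $A^\circ$ and $D^\circ$, we obtain a solution of the linearization of \eqref{eq:N} and \eqref{eq:tp}. Its $t$-component vanishes, because $t$ is a simple zero. The other components then vanish, because the linearization of \eqref{eq:N} is invertible. So $H^0(\N_f)=0$.

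An isomorphism $\overline{\QQ}_p\simeq\CC$ over the fraction field of $R$ turns $f$ into an isolated map to the complex threefold $Y$ whose point lies outside $Z$. This proves Theorem \ref{main}. \qed

\end{document}
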